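\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{S}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Periodic Schr\"odinger map flow]{Periodic Schr\"odinger map flow on K\"ahler manifolds: the sharp Sobolev threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35Q55; Secondary: 35A02, 35B30}
\keywords{Schr\"odinger map flow; K\"ahler manifolds; energy space; unconditional uniqueness; ill-posedness.}

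\begin{abstract}
Wei-Yue Ding conjectured that the one-dimensional Schr\"odinger map flow into compact K\"ahler manifolds is globally well-posed. For maps from the circle, Wang--Zhou proved this in $H^k$ with $k\geq2$. In this article we prove global well-posedness in $H^s$ for every real $s\geq1$ and every complete K\"ahler target with bounded sectional curvature. Uniqueness holds among all weak solutions of finite energy, and these solutions conserve energy. Jerrard--Smets had left both questions open even for the target $\mathbb S^2$. We also show that the range $s\geq1$ is optimal: there is a compact K\"ahler surface for which the flow has no continuous extension to $H^s$ for any $s<1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,J,h)$ be a connected K\"ahler manifold with Levi-Civita connection $\nabla$ and distance $d$, and let $\T=\R/2\pi\Z$. The K\"ahler form induces a symplectic structure on the loop space $C^\infty(\T,N)$. The Hamiltonian flow of the energy $E(u)=\frac12\int_{\T}|u_x|^2$ is the Schr\"odinger map flow
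\begin{equation}\label{smf}
\partial_tu=-J\nabla_x\partial_xu,\qquad u|_{t=0}=u_0 .
\end{equation}
We define $H^s(\T,N)$ by means of a fixed proper embedding of $N$ in a Euclidean space. The local theory is due to Ding--Wang \cite{DW1,DW2}; see also McGahagan \cite{McG}. We need only the following part of it.

\begin{theorem}[Local existence \cite{DW2}]\label{local}
If $N$ is complete and $u_0$ is smooth, then \eqref{smf} has a smooth solution for a short time.
\end{theorem}

\subsection{Ding's conjecture and the energy space}
Ding \cite{Ding} conjectured that the flow from a one-dimensional domain into a compact K\"ahler manifold is globally well-posed. Building on Chang--Shatah--Uhlenbeck \cite{CSU}, Rodnianski--Rubinstein--Staffilani \cite{RRS} proved this in $H^k$, $k\geq2$, on the line, and on the circle when $N$ is a Riemann surface. For higher-dimensional targets their obstacle was the holonomy of the loop $u(t)$, which is time-dependent and non-abelian. Wang--Zhou avoided it by using balance laws and a div-curl lemma.

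\begin{theorem}[Wang--Zhou \cite{WZ}]\label{wz}
Let $N$ be a complete K\"ahler manifold with bounded geometry. For $k\geq2$, every $u_0\in H^k(\T,N)$ gives rise to a unique solution $u\in C([0,\infty),H^k(\T,N))$ of \eqref{smf}.
\end{theorem}

The conserved energy controls only the $H^1$ norm, and the scaling-critical space is $H^{1/2}$. For $N=\mathbb S^2$, Jerrard--Smets \cite{JS} pointed out that the global weak solutions in $L^\infty_tH^1_x$ were not known to be unique or to conserve energy. They proved a weak-strong stability estimate modulo translations, and discontinuity of the flow in the weak topology of $H^{1/2}$. We refer to de Laire \cite[\S2.3]{dL} for further results on $\mathbb S^2$, above $H^{3/2}$ on the circle and in the energy space on the line.

In this article a \emph{weak solution} on an interval $I$ is a continuous map $u:I\times\T\to N$ with $u_x\in L^\infty_{\rm loc}(I,L^2)$ such that
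\begin{equation}\label{weak}
\partial_tf(u)+\partial_x\big(df(Ju_x)\big)=\nabla^2f(u_x,Ju_x)\qquad\text{for all }f\in C^\infty(N),
\end{equation}
in the sense of distributions. For smooth maps this is \eqref{smf}. For $N=\mathbb S^2$, the chain rule shows that the weak solutions are exactly the distributional solutions of $u_t+\partial_x(u\times u_x)=0$ in $L^\infty_{\rm loc}H^1$. Our main results are as follows.

\begin{theorem}[Global well-posedness]\label{main}
Let $N$ be a complete K\"ahler manifold with bounded sectional curvature, and let $s\geq1$ be real. For every $u_0\in H^s(\T,N)$, problem \eqref{smf} has a weak solution $u\in C(\R,H^s(\T,N))$. It conserves energy, and it is the only weak solution with datum $u_0$ on any interval containing $0$. For every $T>0$, the map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T],H^s)$.
\end{theorem}

Uniqueness follows from a stability estimate which needs neither completeness nor a curvature bound.

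\begin{theorem}[Stability]\label{stab}
Let $N$ be any K\"ahler manifold. Let $u,\tilde u$ be weak solutions on a bounded interval $I$, with values in a compact set $\cK$ and with $\|u_x(t)\|_{L^2},\|\tilde u_x(t)\|_{L^2}\leq m$. There is $C=C(N,\cK,m)$ such that $\int_I\int_{\T}|u_x|^4\leq C(1+|I|)$ and
\[
\|d(u(t),\tilde u(t))\|_{L^2}\leq Ce^{C|t-t_0|}\|d(u(t_0),\tilde u(t_0))\|_{L^2},\qquad t,t_0\in I.
\]
\end{theorem}

Although $H^1$ lies half a derivative above scaling, the range in Theorem \ref{main} cannot be enlarged.

\begin{theorem}[Ill-posedness]\label{ill}
There are a smooth K\"ahler metric on $N=\C^2/(\Z+i\Z)^2$, a time $T_0>0$, and two sequences of smooth solutions which converge in $C([0,T_0],H^s)$, for every $s<1$, to maps $u$ and $\tilde u$ such that
\[
u(0)=\tilde u(0),\qquad u\not\equiv\tilde u\ \text{ on }[0,T]\times\T\ \text{ for every }0<T\leq T_0 .
\]
In particular, for no $s<1$ and no $T>0$ does the flow on smooth data extend to a continuous map $H^s(\T,N)\to C([0,T],L^2)$.
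\end{theorem}

\begin{remark}
Thus Ding's conjecture on the circle holds in $H^s$ if and only if $s\geq1$. We do not decide whether special targets, such as the round sphere, admit a theory for $1/2<s<1$.
\end{remark}

The proof of well-posedness has two ingredients. First, we show that the $L^4$ estimate of Zygmund \cite{Zyg} and Bourgain \cite{Bou} survives an arbitrary bounded time-dependent Hermitian twist. This removes the holonomy obstacle from the moving frame method of \cite{CSU,RRS}. Second, a weak solution is too rough for that method, so we regularize it by a center of mass, as in Karcher \cite{Kar}. A cubic curvature correction makes the error in the equation cubic in the increments of $u$; estimating such errors by increments is in the spirit of Constantin--E--Titi \cite{CET}. We then compare two solutions along geodesics, as McGahagan \cite{McG} does at higher regularity. Theorem \ref{wz} is not used.

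For ill-posedness we place a lacunary free wave, whose energy below frequency $\lambda$ is about $(\log\lambda)^{1+\alpha}$, in a flat complex curve of $N$. Roughly, a transverse perturbation of size $b$ grows according to $\dot b\approx b|\log b|^{1+\alpha}$, and this equation violates Osgood's uniqueness condition.

In higher dimensions, small data in critical spaces on $\R^d$ were treated by Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT} for the sphere and by Li \cite{Li} for compact K\"ahler targets. Recently Tu--Zhou \cite{TZ} developed the method of \cite{WZ} to prove local well-posedness on tori of dimension $d\geq2$ for $s>d/2+5/6$, with uniqueness among limits of smooth solutions.

\subsection{Outline of the article}
Section \ref{NP} fixes the notation. Section \ref{AC} proves an almost conservation law, which is needed only for Theorem \ref{ill}. Sections \ref{ST} and \ref{RE} contain the Strichartz estimate and the regularization. Theorems \ref{main} and \ref{stab} are proved in Section \ref{GW}, and Theorem \ref{ill} in Sections \ref{AP} and \ref{IP}.

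\section{Notations and Preliminaries}\label{NP}

The circle carries the measure $dx/2\pi$. We write $\|\cdot\|$ for the norm of $L^2(\T)$, $\|\cdot\|_{L^p_x}$ for other norms at a fixed time, and $\|\cdot\|_p$ for the norm of $L^p(I\times\T)$. If $I=[t_0,t_0+\tau]$ with $\tau\leq1$, we put
\[
\|w\|_X=\|w\|_{L^\infty L^2}+\tau^{-1/8}\|w\|_4 .
\]
The Fourier projection onto a set $A$ of frequencies is $P_A$. The projections onto $|k|\leq\lambda$, $|k|>\lambda$ and $2^j\leq|k|<2^{j+1}$ are $P_{\leq\lambda}$, $P_{>\lambda}$ and $P_j$. By M.~Riesz's theorem, projections onto intervals are uniformly bounded on $L^{4/3}$ and $L^4$.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $N$ and on a compact set containing the images of the maps. They may depend on the energy only in Section \ref{GW}.

We write $i$ for $J$, and $\langle\cdot,\cdot\rangle$ for the Hermitian product with real part $h$, linear in the first slot. Let $(a,b)=\int_{\T}\langle a,b\rangle$. With $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, define
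\[
S(X,Y,Z)=\tfrac12\big(R(X,Y)Z-JR(JX,Y)Z\big),\qquad \Theta(a,b;c,e)=\langle S(a,c,b),e\rangle .
\]
By the K\"ahler identities,
\begin{equation}\label{RS}
R(X,Y)Z=S(X,Y,Z)-S(Y,X,Z),
\end{equation}
and $\Theta$ is complex linear and symmetric in $a,b$, and antilinear and symmetric in $c,e$. Split $\nabla_X\Theta=\nabla'_X\Theta+\nabla''_X\Theta$ into its parts linear and antilinear in $X$. By the second Bianchi identity, $\nabla'_X\Theta(a,b;c,e)$ is symmetric in $X,a,b$.

A map or section is \emph{regular} if it is smooth in $x$ and, together with all its $x$-derivatives, Lipschitz in $t$. For a regular map $v$ put
\[
D=\nabla_x,\quad L=i\nabla_t-D^2,\quad q=v_x,\quad \cE=\cE(v)=iv_t-Dq,\quad \rho=S(q,q,\cdot).
\]
So $v$ is a solution exactly when $\cE(v)=0$. For a general smooth map $u$, \eqref{weak} holds with $-df(J\cE(u))$ added on the right. The endomorphism $\rho$ is Hermitian, because $2i\rho=R(Jq,q)$. Inserting $v_t=-i(Dq+\cE)$ in \eqref{RS} gives
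\begin{equation}\label{curv}
Lq=D\cE,\qquad [\nabla_t,D]=R(v_t,q)=-i(D\rho)+F,\qquad |F|\lesssim|q|^3+|q||\cE| .
\end{equation}
Finally, $L_0=i\partial_t-\partial_x^2$ and $U(t)=e^{-it\partial_x^2}$. A \emph{free wave} is a function $U(t)\varphi_0$ with $\varphi_0\in L^2$.

\section{An almost conservation law}\label{AC}

We show that the energy below a large frequency $\kappa$ is nearly constant. The functional is a covariant version of the first two terms of the perturbation determinant used by Killip--Vi\c san--Zhang \cite{KVZ} for the cubic Schr\"odinger equation.

\begin{lemma}\label{acl}
Let $v$ be smooth on $I\times\T$ with $\|v_x(t)\|\leq m$, and let $\kappa\geq m^2\geq1$. Put $p_\kappa=(\kappa+D)^{-1}v_x$ and $M_\kappa=\|\kappa p_\kappa\|^2$. Then for $t,t'\in I$,
\[
|M_\kappa(t)-M_\kappa(t')|\lesssim\kappa^{-1/2}m\big(m^2+\|v_x\|_4^4\big)+\kappa\|v_x\|_4\|\cE(v)\|_{4/3}.
\]
\end{lemma}

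\begin{proof}
Write a prime on a section for $D$. Let $p=p_\kappa$ and $r=(\kappa-D)^{-1}q$, so that $q=\kappa p+p'=\kappa r-r'$. Put $g=|q|+\kappa|p|+\kappa|r|$ and $\delta=\kappa^{-1/2}m\leq1$. The resolvents are dominated pointwise by convolution with $e^{-\kappa|x|}$ on $\R$. Hence
\[
\|g\|\lesssim m,\quad \|g\|_{L^4_x}\lesssim\|q\|_{L^4_x},\quad |p'|,|r'|\leq g,\quad |p|+|r|\lesssim\min(\delta,g/\kappa).
\]
We use $\equiv$ for equality up to $O(\kappa^{-1}\delta\|q\|_{L^4_x}^4+\|q\|_{L^4_x}\|\cE\|_{L^{4/3}_x})$. Integrands bounded by $g^3(|p|+|r|)^2$ or by $g|\cE|$ are then negligible. Abbreviate $[ab;ce]=\int_{\T}\Theta(a,b;c,e)$.

By \eqref{curv} we have $[L,D]=\rho'+iF$, so
\begin{equation}\label{Lp}
(\kappa+D)Lp=\cE'-(\rho'+iF)p,\qquad(\kappa-D)Lr=\cE'+(\rho'+iF)r .
\end{equation}
Integrating by parts, we obtain
\begin{equation}\label{I2}
i\tfrac{d}{dt}(p,q)=(Lp,q)-(p,Lq)\equiv-(\rho'p,r)=(\rho p',r)+(\rho p,r')=[qq;qr]-[qp;qq].
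\end{equation}

Next we differentiate $[qp;rr]$, using $i\nabla_t=D^2+L$. The term with $Lq=\cE'$ is negligible after an integration by parts. In \eqref{Lp} write $\rho'p=(\rho p)'-\rho p'$, and similarly for $r$. This splits each of $Lp,Lr$ into a part with $L^{4/3}_x$ norm $O(\|\cE\|_{L^{4/3}_x}+\kappa^{-1}\|q\|^3_{L^4_x})$ and a part with $L^\infty_x$ norm $O(\|q\|_{L^4_x}\|\cE\|_{L^{4/3}_x})$. They are multiplied by at most $|q|(|p|+|r|)^2$, which is $O(\delta^2\|q\|_{L^4_x})$ in $L^4_x$ and $O(1)$ in $L^1_x$. So these terms are negligible too, and
\begin{align*}
i\tfrac d{dt}[qp;rr]&\equiv[q''p;rr]+[qp'';rr]-2[qp;r''r]+\int(\nabla'_{q'}\Theta-\nabla''_{q'}\Theta)(q,p;r,r)\\
&\equiv2[qp;r'r']-2[q'p';rr]\\
&\qquad+\int\Big((\nabla'_{q'}\Theta-\nabla''_{q'}\Theta)(q,p;r,r)-\nabla_q\Theta(q',p;r,r)\Big).
\end{align*}
In the last integral the $\nabla'$ terms cancel by the Bianchi identity. The $\nabla''$ terms equal $-\partial_x(\nabla''_q\Theta(q,p;r,r))$ up to negligible terms. Since $q'=\kappa p'+p''$, one more integration by parts gives $[q'p';rr]\equiv[p'p';qr]$. Substituting $p'=q-\kappa p$ and $r'=\kappa r-q$, we find
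\[
\tfrac i2\tfrac d{dt}[qp;rr]\equiv[qp;qq]-[qq;qr]+\kappa^2\big([qp;rr]-[pp;qr]\big).
\]
The last term equals $\kappa^2([p'p;rr]+[pp;r'r])=-\frac{\kappa^2}2\int\nabla_q\Theta(p,p;r,r)\equiv0$. Together with \eqref{I2} this gives $\frac d{dt}\big((p,q)+\frac12[qp;rr]\big)\equiv0$. It remains to note that $\kappa\operatorname{Re}(p,q)=M_\kappa$ and $\kappa|[qp;rr]|\lesssim m^2\delta^2$.
\end{proof}

\section{A Strichartz type lemma with holonomy}\label{ST}

Throughout this section $I=[t_0,t_0+\tau]$ with $\tau\leq1$.

\begin{lemma}\label{lin}
Let $B(t)$ be a measurable family of Hermitian matrices with $|B|\leq1$. Let $iw_t=(\partial_x+iB)^2w$ and $w(t_0)=w_0$. Then
\begin{equation}\label{L4}
\|w\|_4^4\lesssim\tau\|w_0\|^4+\tau^{1/2}\|w_0\|^2\sup_A\|P_Aw_0\|^2,
\end{equation}
where $A$ runs over the intervals of length $1/\tau$. If instead $iw_t-(\partial_x+iB)^2w=G_1+G_2$, then
\begin{equation}\label{inh}
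\|w\|_X\lesssim\|w_0\|+\tau^{1/8}\|G_1\|_{4/3}+\|G_2\|_{L^1L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The Fourier coefficients satisfy $\dot a_k=i(k+B)^2a_k$, so $b_k=|a_k|$ is constant. By Plancherel, $\|w\|_4^4=\sum_l\int_I|\sum_k\langle a_{k+l},a_k\rangle|^2dt$. Fix $l\neq0$ and write $\langle a_{k+l},a_k\rangle=e^{i(l^2+2kl)t}h_k(t)$. The terms in $B^2$ and $kB$ cancel on differentiation, so
\[
|h_k|\leq b_kb_{k+l},\qquad|\dot h_k|=2|l||\langle Ba_{k+l},a_k\rangle|\leq2|l|b_kb_{k+l}.
\]
Let $I'\subset I$ have length $\ell=\min(\tau,1/|l|)$. Majorize $1_{I'}$ by a nonnegative function with integral $O(\ell)$ and Fourier support in $[-1/\ell,1/\ell]$. For constants $c_k$ this gives
\[
\int_{I'}\Big|\sum_kc_ke^{2iklt}\Big|^2dt\lesssim\ell\sum_{2|ll'|\leq1/\ell}\ \sum_k|c_k||c_{k+l'}|,
\]
where the outer sum is over $l'$. If $\ell=1/|l|$, only $l'=0$ occurs. So $|ll'|\leq1/\tau$ in either case. Now write $h_k(t)=h_k(t_1)+\int_{t_1}^t\dot h_k$ with $t_1\in I'$, apply Minkowski's inequality, and use $\ell|l|\leq1$. Covering $I$ by $O(\tau/\ell)$ such intervals, and including the trivial case $l=0$, we get
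\[
\|w\|_4^4\lesssim\tau\sum_{|ll'|\leq1/\tau}\ \sum_kb_kb_{k+l}b_{k+l'}b_{k+l+l'},
\]
now summed over both $l$ and $l'$. The terms with $ll'=0$ contribute at most $2\tau\|w_0\|^4$. In the others we may assume by symmetry that $0<|l|\leq\tau^{-1/2}$ and $|l'|\leq1/\tau$. Cauchy--Schwarz in $l'$ and then in $k$ proves \eqref{L4}.

In particular $\|w\|_4\lesssim\tau^{1/8}\|w_0\|$. The evolution is unitary, so \eqref{inh} follows from Duhamel's formula, duality, Minkowski's inequality and the Christ--Kiselev lemma \cite{CK}. That lemma says that an integral operator bounded from $L^{p_1}_t$ to $L^{p_2}_t$, with $p_1<p_2$ and values in Banach spaces, keeps a comparable bound when its kernel is restricted to $t'<t$.
\end{proof}

\begin{lemma}\label{frame}
Let $v$ be regular on $I\times\T$, and suppose that $\cF=\big\||v_x|^3+|v_x||\cE(v)|\big\|_1$ is sufficiently small. Then $v^*TN$ has a unitary frame in which $D=\partial_x+iB(t)$, with $B$ as in Lemma \ref{lin}. Let $w$ be a regular section, written in this frame, and let $w_B$ solve $i\partial_tw_B=(\partial_x+iB)^2w_B$ with $w_B(t_0)=w(t_0)$. Then
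\begin{equation}\label{wB}
\|w-w_B\|_X\lesssim\tau^{1/8}\big(\|Lw\|_{4/3}+\|v_x\|_4^2\|w\|_4\big)+\cF\|w\|_{L^\infty L^2}.
\end{equation}
Consequently, if $\|v_x\|_4+\|\cE(v)\|_{4/3}$ is sufficiently small, then
\begin{equation}\label{cov}
\|w\|_X\lesssim\|w(t_0)\|+\|Lw\|_{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
The derivative $D_t=\nabla_t-i\rho$ is compatible with the Hermitian product, and $[D_t,D]=F$ by \eqref{curv}. Take a unitary frame $e$ on $I\times[0,2\pi]$ with $D_te(t,0)=0$ and $De=0$. Then $DD_te=-Fe$, so $|D_te|\lesssim\|F(t)\|_{L^1_x}$. Thus the holonomy, defined by $e(t,2\pi)=e(t,0)H(t)$, satisfies $|\dot H|\lesssim\|F(t)\|_{L^1_x}$.

The spectrum of $H(t_0)$ omits an open arc of length $2\pi/\dim_\C N$. If $\cF$ is small, the spectra of all the $H(t)$ omit the middle half of that arc. A single branch of the logarithm then gives $H=e^{-2\pi iB}$ with $B$ Hermitian, $|B|\leq1$ and $|\dot B|\lesssim|\dot H|$. The frame $e\,e^{ixB}$ is periodic. In it, $D=\partial_x+iB$ and $D_t=\partial_t+A$ with $\|A\|_{L^1L^\infty}\lesssim\cF$. Hence
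\[
iw_t-(\partial_x+iB)^2w=Lw+\rho w-iAw,
\]
and \eqref{inh} gives \eqref{wB}. Absorbing the last two terms gives \eqref{cov}.
\end{proof}

\section{Some calculus for regularized maps}\label{RE}

Let $u$ be a map on $I\times\T$ with $\|u_x(t)\|\leq m$, where $m\geq1$. Let $\omega_\ep(t,x)$ be the diameter of $u(t,[x-\ep,x+\ep])$, and put
\[
Q_\ep(t,x)^4=\ep^{-7/3}\iint_{[x-\ep,x+\ep]^2}\frac{d(u(t,y),u(t,y'))^4}{|y-y'|^{11/3}}\,dy\,dy',
\]
\[
a(\sigma)=\sigma^{-1}\|d(u(t,x+\sigma),u(t,x))\|_4 .
\]
So $\ep Q_\ep$ is the scale-invariant $W^{2/3,4}$ seminorm of $u$ on $[x-\ep,x+\ep]$. Let $[\cdot]_{1/2}$ denote the $H^{1/2}$ seminorm on that interval. The inequalities of Morrey and H\"older, and the bound $\omega_\ep\leq\int_{x-\ep}^{x+\ep}|u_y|$, give
\begin{equation}\label{osc}
\omega_\ep+[u]_{1/2}\lesssim\ep Q_\ep,\qquad\omega_\ep\lesssim m\ep^{1/2},\qquad\|\omega_\ep(t)\|\lesssim m\ep .
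\end{equation}
By Fubini's theorem,
\begin{equation}\label{Qa}
\|Q_\ep\|_4^4\lesssim\int_0^{2\ep}\Big(\frac\sigma\ep\Big)^{4/3}a(\sigma)^4\frac{d\sigma}\sigma\lesssim\|u_x\|_4^4 .
\end{equation}
Fix $0\leq\phi\in C_c^\infty(-1,1)$ with integral one, and let $\phi_\ep=\ep^{-1}\phi(\cdot/\ep)$.

\begin{lemma}\label{reg}
Let $u$ as above be a smooth map, or a weak solution, in which case we set $\cE(u)=0$. If $m^2\ep$ is sufficiently small, there is a regular map $v=u^\ep$, smooth if $u$ is, such that
\begin{gather}
d(u,v)+\ep|v_x|+\ep^2|Dv_x|\lesssim\omega_\ep,\label{r1}\\
\ep^{-1}|\cE(v)|+|D\cE(v)|\lesssim Q_\ep^3+Q_\ep^2\int_{x-\ep}^{x+\ep}|u_y|^2dy+\ep^{-2}\int_{x-\ep}^{x+\ep}|\cE(u)|\,dy .\label{r2}
\end{gather}
In any fixed coordinate chart we also have, locally uniformly,
\begin{equation}\label{r3}
|v_x-\phi_\ep*u_x|\lesssim\ep^{-1}\omega_\ep^2 .
\end{equation}
\end{lemma}

\begin{proof}
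\emph{Step 1: a corrected logarithm.} For $z$ near $p\in N$ put
\[
\Psi(p,z)=\xi-\tfrac13S_p(\xi,\xi,\xi)\in T_pN,\qquad\xi=\exp_p^{-1}z .
\]
In normal coordinates at $p$ we have $J=i+O(|\xi|^2)$, and the Christoffel symbols are $\Gamma(X,Y)=\frac13(R(\xi,X)Y+R(\xi,Y)X)+O(|\xi|^2)$. By \eqref{RS}, up to errors $O(|\xi|^2|X|^2)$,
\[
\nabla^2_z\xi(X,JX)=-\Gamma(X,iX)=\tfrac{2i}3S(X,\xi,X),\qquad\nabla_z^2\big(S_p(\xi,\xi,\xi)\big)(X,JX)=2iS(X,\xi,X).
\]
The linear terms cancel in $\Psi$, and so
\begin{equation}\label{kill}
|\nabla_z^2\Psi(p,z)(X,JX)|\lesssim d(p,z)^2|X|^2 .
\end{equation}

\emph{Step 2: definition of $v$.} Let $v(t,x)$ be the zero near $u(t,x)$ of
\[
\Phi(t,x,p)=\int\phi_\ep(x-y)\Psi(p,u(t,y))\,dy .
\]
In any chart $\Psi(p,z)=z-p+O(|z-p|^2)$. Since $\omega_\ep$ is small, $p\mapsto p+\Phi$ is a contraction of a small ball about $u(t,x)$. So the zero exists, is unique there, and satisfies $d(u,v)\lesssim\omega_\ep$. By \eqref{weak}, $\Phi$ and all its $(x,p)$-derivatives are Lipschitz in $t$. Hence $v$ is regular. Differentiating $\Phi(t,x,v)=0$ in $x$ gives \eqref{r3}.

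\emph{Step 3: the estimates.} Fix $(t_0,x_0)$ and use normal coordinates centered at $v(t_0,x_0)$. There $\exp_p^{-1}z-(z-p)$ vanishes to third order at $(p,z)=(0,0)$. Therefore
\[
\Psi=z-p+G(p,z),\qquad d_z\Psi\circ J=i+H_1(p,z),\qquad\nabla_z^2\Psi(X,JX)=H_2(p,z)(X,X),
\]
where $G$ vanishes to third order and $H_1,H_2$ vanish to second order at $(0,0)$. For $H_2$ this is \eqref{kill}. Below, these functions are evaluated at $(v(t,x),u(t,y))$, the kernels at $x-y$, and integrals are in $y$.

We have $v=\phi_\ep*u+\int\phi_\ep G$, and $|u|\lesssim\omega_\ep$ on $[x_0-\ep,x_0+\ep]$. Successive differentiation gives, at $(t_0,x_0)$,
\begin{equation}\label{dv}
|\partial_x^jv|\lesssim\ep^{-j}\omega_\ep,\qquad|\partial_x^j(v-\phi_\ep*u)|\lesssim\ep^{-j}\omega_\ep^3,\qquad j\leq3 .
\end{equation}
This proves \eqref{r1}. Differentiating $\Phi(t,x,v)=0$ in $t$ and using \eqref{weak}, we get for almost every $t$
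\[
\Big(1-\int\phi_\ep\partial_pG\Big)v_t=-i\partial_x^2(\phi_\ep*u)-\int\phi_\ep'H_1u_y+\int\phi_\ep\big(H_2(u_y,u_y)-(i+H_1)\cE(u)\big).
\]
For the second term on the right we use the duality of $H^{1/2}$ and $H^{-1/2}$: for fixed $\chi\in C_c^\infty(-1,1)$,
\[
\Big|\int\chi\Big(\frac{x_0-y}\ep\Big)b\,u_y\,dy\Big|\lesssim\big(\sup|b|+[b]_{1/2}\big)[u]_{1/2}.
\]
By \eqref{osc}, the right side is $O((\ep Q_\ep)^3)$ for $b=H_1(0,u)$, and $O((\ep Q_\ep)^2)$ for $b=\partial_pH_1(0,u)$. The latter occurs only multiplied by $v_x=O(Q_\ep)$. Estimating all other terms directly and using \eqref{dv}, we obtain at $(t_0,x_0)$, for $j=0,1$,
\[
\ep^{j-1}|\partial_x^j(iv_t-v_{xx})|\lesssim Q_\ep^3+Q_\ep^2\int_{x_0-\ep}^{x_0+\ep}|u_y|^2+\ep^{-2}\int_{x_0-\ep}^{x_0+\ep}|\cE(u)| .
\]
At the center of the coordinates, $\cE(v)=iv_t-v_{xx}$ and $D\cE(v)=\partial_x(iv_t-v_{xx})+O(|v_x|^3)$. This proves \eqref{r2}.
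\end{proof}

\section{Global well-posedness in the energy space and above}\label{GW}

In this section constants may depend on $m$, and we assume $m\geq1$. Replacing $J$ by $-J$ reverses time, so we work forward in time.

\begin{proof}[Proof of Theorem \ref{stab}]
\emph{Step 1: the $L^4$ bound.} We may assume $|I|\leq1$. Divide $I$ into $K\lesssim1+\|Q_\ep\|_4^4$ intervals $I_l$, on each of which $\|Q_\ep\|_4$ is at most a small constant. By Lemma \ref{reg}, on $I_l$ we may apply \eqref{cov} to $w=u^\ep_x$. Here $\|w(t)\|\lesssim1$, and $Lw=D\cE(u^\ep)$ is $O(1)$ in $L^{4/3}(I_l\times\T)$. Therefore
\begin{equation}\label{sub}
\|u^\ep_x\|_4^4\lesssim\sum_l|I_l|^{1/2}\leq K^{1/2}\lesssim1+\|Q_\ep\|_4^2 .
\end{equation}
This bound is sublinear, which will let us remove the regularization without knowing that $u_x\in L^4$.

Interpolation between $L^2_x$ and $L^\infty_x$ gives $a(\sigma)\lesssim\sigma^{-1/4}$. Fix $\sigma_0>0$, and put $\nu(\sigma)=\max(1,(\sigma_0/\sigma)^{1/4})$. Then $A=\sup_{\sigma>0}a(\sigma)/\nu(\sigma)$ is finite. Since $4/3>1$, \eqref{Qa} gives $\|Q_\ep\|_4\lesssim A\nu(\ep)$. For $\sigma\leq1$ take $\ep=\gamma\sigma$ with $\gamma$ small, so that $\nu(\ep)\leq\gamma^{-1/4}\nu(\sigma)$. The triangle inequality, \eqref{r1} and \eqref{sub} yield
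\[
a(\sigma)\leq\|u^\ep_x\|_4+C\gamma\|Q_\ep\|_4\lesssim\big(1+\gamma^{-1/8}A^{1/2}+\gamma^{3/4}A\big)\nu(\sigma).
\]
For $\sigma\geq1$ we have $a(\sigma)\lesssim1$. Fixing $\gamma$ small enough, we conclude that $A\lesssim1$ uniformly in $\sigma_0$. Letting $\sigma_0\to0$ gives $\sup a\lesssim1$. By Fatou's lemma, $\|u_x\|_4\lesssim1$.

\emph{Step 2: the difference estimate.} Let $\eta$ be a small constant. By Step 1 and iteration, it suffices to consider an interval $I=[t_0,t_0+\tau]$, $\tau\leq1$, on which $\|u_x\|_4+\|\tilde u_x\|_4\leq\eta$, and to prove
\begin{equation}\label{goal}
\|d(u,\tilde u)\|_{L^\infty L^2}\lesssim\ep\qquad\text{for every }\ep>\|d(u(t_0),\tilde u(t_0))\| .
\end{equation}
As $\cK$ has finite diameter, we may assume that $\ep$ is small. Let $v=u^\ep$ and $\tilde v=\tilde u^\ep$, and let $Q$ be the sum of the two functions $Q_\ep$. By \eqref{Qa}, $\|Q\|_4\lesssim\eta$.

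As long as $\|d(v(t),\tilde v(t))\|\leq\ep^{1/2}$, interpolation with $H^1$ gives $d(v,\tilde v)\lesssim\ep^{1/4}$. So $w=\exp_v^{-1}\tilde v$ is a regular section of $v^*TN$. In normal coordinates centered at a given point $v(t,x)$ we have $w=\tilde v-v+G(v,\tilde v)$, with $G$ vanishing to third order. Also $J(\tilde v)-i=O(|w|^2)$ and $\Gamma(\tilde v)=O(|w|)$, while $Lw=L_0w+O(|v_x|^2|w|)$ at the center. Hence
\[
|Lw|\lesssim|\cE(v)|+|\cE(\tilde v)|+|w|\big(|v_x|+|\tilde v_x|\big)^2+|w|^2\big(|Dv_x|+|D\tilde v_x|\big).
\]
By Lemma \ref{reg}, $W=w/\ep$ satisfies
\[
\|W(t_0)\|\lesssim1,\qquad|LW|\lesssim Q^3+Q^2+Q^2|W|+Q|W|^2 .
\]
Let $Y(t)=\|W\|_{L^\infty L^2}+\|W\|_4$, with norms over $[t_0,t]$. Then \eqref{cov} gives $Y\leq C(1+\eta^2Y+\eta Y^2)$, and $Y(t_0)\leq C$. For small $\eta$ and $\ep$, continuity shows that $w$ is defined on all of $I$ and that $Y\leq2C$. With \eqref{osc} and \eqref{r1}, this proves \eqref{goal}.
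\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Uniqueness follows from Theorem \ref{stab}.

\emph{Step 1: smooth solutions.} Let $u$ be a smooth solution on a bounded interval starting at $0$. It conserves energy, since $Lu_x=0$. A complete noncompact manifold with bounded sectional curvature carries a smooth proper function $f\geq0$ with bounded gradient and Hessian \cite{Tam}. By \eqref{weak}, $\frac d{dt}\int f(u)=O(m^2)$. The loops $u(t)$ have bounded length. So $u$ stays in a compact set determined by $u_0(0)$, $m$ and the length of the interval.

Put $q_a=D^au_x$. By induction from $Lq_0=0$ and $[L,D]=iR(-iq_1,q_0)$, the section $Lq_k$ is a sum of contractions of $\nabla^jR$ and $J$ with $q_{a_1},\dots,q_{a_{j+3}}$, where $j+\sum a_l=k$. At a fixed time with $q_0\not\equiv0$, define $\lambda\geq1$ by $\sum_{a\leq k}\|q_a\|_{L^4_x}=\lambda^k\|q_0\|_{L^4_x}$. At that time there is a frame with $D=\partial_x+iB$ and $|B|\leq1$. So the Gagliardo--Nirenberg inequalities give
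\[
\|q_a\|_{L^4_x}\lesssim\lambda^a\|q_0\|_{L^4_x}\quad(a\leq k),\qquad\|q_a\|_{L^\infty_x}\lesssim\lambda^{a+1/4}\|q_0\|_{L^4_x}\lesssim\lambda^{a+1/2}\quad(a<k).
\]
The last step uses $\|q_0\|_{L^4_x}^2\leq m\|q_0\|_{L^\infty_x}$. Placing three factors in $L^4_x$ and the others in $L^\infty_x$, and integrating in time, we get
\[
\|Lq_k\|_{4/3}\lesssim_k\|u_x\|_4^2\sum_{a\leq k}\|q_a\|_4 .
\]
By Theorem \ref{stab}, the time interval splits into boundedly many pieces on which $\|u_x\|_4$ is small. Applying \eqref{cov} on each gives $\sum_{a\leq k}\|q_a(t)\|\lesssim_k\sum_{a\leq k}\|q_a(0)\|$. At bounded energy, $1+\sum_{a<k}\|q_a\|$ and $1+\|u\|_{H^k}$ are comparable, again by Gagliardo--Nirenberg. Thus
\begin{equation}\label{tame}
\|u(t)\|_{H^k}\lesssim_{k,T}1+\|u_0\|_{H^k},\qquad|t|\leq T .
\end{equation}
So $u$ extends smoothly to the end of any bounded interval of existence. By Theorem \ref{local}, it is global.

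\emph{Step 2: rough data.} We follow the method of Bona--Smith \cite{BS}. Let $\mathcal C\subset H^s(\T,N)$ be compact and let $k>s$ be an integer. Let $u$ be the solution with a smooth datum $u_0\in\mathcal C$. For $j\geq j_1(\mathcal C)$, let $u^j$ be the solution with datum $\pi_N(P_{\leq2^j}u_0)$, where $\pi_N$ is the nearest point projection onto $N$. These data are bounded in $H^1$. Theorem \ref{stab}, \eqref{tame} and Moser's inequality give, for $|t|\leq T$,
\begin{align*}
2^{js}\|P_ju(t)\|&\lesssim2^{js}\|u(t)-u^j(t)\|+2^{j(s-k)}\|u^j(t)\|_{H^k}\\
&\lesssim2^{js}\|P_{>2^j}u_0\|+2^{j(s-k)}\big(1+\|P_{\leq2^j}u_0\|_{H^k}\big).
\end{align*}
By Young's inequality the right side is square summable in $j$, with tails that are uniformly small on $\mathcal C$. Theorem \ref{stab} controls differences at low frequencies. Hence any sequence of smooth data converging in $H^s$ produces a Cauchy sequence in $C([-T,T],H^s)$. Smooth maps are dense, so the flow extends continuously to $H^s(\T,N)$. Since $s\geq1$, both \eqref{weak} and the conservation of energy pass to the limit.
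\end{proof}

\section{A priori estimates below the energy space}\label{AP}

From now on $\alpha=1/100$, and $\C^2$ carries a fixed smooth K\"ahler metric which is periodic under $(\Z+i\Z)^2$. The quotient is compact, so the estimates of Sections \ref{NP}--\ref{RE} hold with uniform constants for maps into $\C^2$. Put
\[
\Lambda_n=n^{-20}2^n,\qquad\Pi_n=P_{\leq\Lambda_n}.
\]

\begin{proposition}\label{apr}
There is $n_0$ with the following property. Let $u:[0,1]\times\T\to\C^2$ be a smooth solution with $\|P_ju_x(0)\|^2\leq2(1+j)^\alpha$ for all $j\geq0$. Then
\begin{equation}\label{shell}
\|P_ju_x(t)\|^2\lesssim(1+j)^\alpha,\qquad j\geq0,\quad0\leq t\leq1 .
\end{equation}
Moreover, for every $n\geq n_0$ there is a smooth map $v:[0,1]\times\T\to\C^2$ such that, for all intervals $I\subset[0,1]$ of length $n^{-2}$,
\begin{enumerate}
\item[(a)] $\|v-u\|_{L^\infty L^2}+\|\cE(v)\|_{L^{4/3}([0,1]\times\T)}\leq n^22^{-n}$;
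\item[(b)] $\|v_x\|_{L^\infty L^2}\leq n^{1/2+\alpha}$;
\item[(c)] $\|v_x\|_{L^4(I\times\T)}\leq n^\alpha$;
\item[(d)] $\|(1-\Pi_n)v_x\|_{L^4(I\times\T)}\lesssim n^{-1/4+4\alpha}$.
\end{enumerate}
All constants are independent of $u$.
\end{proposition}

\begin{proof}
If $n$ is large depending on $u$, then $v=u$ satisfies (a)--(c). We argue by downward induction. Suppose $n\geq n_0$, and suppose $V$ satisfies (a)--(c) with $10n$ in place of $n$. We shall prove that
\begin{equation}\label{shelln}
\|P_ju_x(t)\|^2\lesssim n^\alpha\qquad(j\leq2n),
\end{equation}
and that $v=V^\ep$, with $\ep=2^{-n}$, satisfies (a)--(d). The proposition follows from these two assertions.

\emph{Step 1: frequency bounds.} Apply Lemma \ref{acl} to $V$ on $[0,1]$, with $m=n$. Since $\|V_x\|_4^4\leq n^3$, we get $|M_\kappa(t)-M_\kappa(0)|\lesssim1$ for $n^{10}\leq\kappa\leq2^{3n}$. As $D$ is skew-adjoint, the spectral theorem gives
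\[
M_{2\kappa}-M_\kappa=3\|2\kappa p_{2\kappa}-\kappa p_\kappa\|^2 .
\]
Let $G_\kappa=\kappa(\kappa+\partial_x)^{-1}$, whose norm from $L^1$ to $L^2$ is $O(\kappa^{1/2})$. From $\kappa p_\kappa=G_\kappa(V_x-\Gamma(V_x,p_\kappa))$ we obtain
\[
\|\kappa p_\kappa-G_\kappa u_x\|\lesssim\kappa^{-1/2}n^2+\kappa\|V-u\|\lesssim1 .
\]
Therefore $\|Gu_x(t)\|\lesssim1+\|Gu_x(0)\|$, both for $G=G_\kappa$ and for $G=G_{2\kappa}-G_\kappa$. The first choice, with $\kappa=n^{10}$, gives $\|P_ju_x(t)\|^2\lesssim(\log n)^{1+\alpha}$ when $2^j\leq n^{10}$. The second has a symbol of size $\min(|k|/\kappa,\kappa/|k|)$, and with $\kappa=2^j$ it gives the rest of \eqref{shelln}.

By \eqref{osc}, \eqref{r3} and properties (a), (b) of $V$,
\[
v_x=\phi_\ep*\sum_{j\leq2n}P_ju_x+O_{L^2_x}(1).
\]
Convolution with $\phi_\ep$ has norm $O(\min(1,2^{n-j}))$ on the range of $P_j$. So for every $A\subset\Z$,
\begin{equation}\label{PA}
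\|P_Av_x(t)\|^2\lesssim n^\alpha\big(1+\#\{j\leq n:P_AP_j\neq0\}\big).
\end{equation}
In particular $\|v_x(t)\|^2\lesssim n^{1+\alpha}$, which gives (b). The right side of \eqref{PA} is $O(n^\alpha\log n)$ if $A$ is an interval of length at most $n^{11}$, or if $A=\{|k|>\Lambda_n/2\}$.

\emph{Step 2: the error.} Let $I=[t_0,t_0+n^{-2}]$. On $I$ we have $\|v_x\|_4\lesssim\|Q_\ep\|_4\lesssim\|V_x\|_4\lesssim n^\alpha$. Interpolation between $L^2$ and $L^\infty$ gives $\|\int_{x-\ep}^{x+\ep}|V_y|^2dy\|_4\lesssim n\ep^{1/2}\|V_x\|_4\lesssim1$. Thus \eqref{r2} yields
\[
\ep^{-1}\|\cE(v)\|_{4/3}+\|D\cE(v)\|_{4/3}\lesssim n^{3\alpha}.
\]
Summing over $n^2$ intervals bounds $\cE(v)$ in $L^{4/3}([0,1]\times\T)$ by $Cn^{3/2+3\alpha}\ep$. Also $\|v-V\|_{L^\infty L^2}\lesssim n\ep$. This proves (a).

\emph{Step 3: the $L^4$ bounds.} On $I$, H\"older's inequality gives $\cF\lesssim n^{-1/2+3\alpha}$, so Lemma \ref{frame} applies to $v$. Write $v_x=gq$, where $g$ is the matrix of the frame. By \eqref{wB} and (b), $\|q-q_B\|_X\lesssim n^{4\alpha}$. Hence
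\begin{equation}\label{qqB}
\|q-q_B\|_4\lesssim n^{-1/4+4\alpha}.
\end{equation}
The matrices $g^{\pm1}$ are bounded, and their $x$-derivatives are $O(1+|v_x|)$. With $K=n^{10}$ it follows that $|P_{>K}g^{\pm1}|\lesssim n^{-4}$. So if $A$ is an interval or the complement of one, and $p\in\{2,4\}$, then
\begin{equation}\label{transfer}
\|P_A(g^{\pm1}f)\|_{L^p_x}\lesssim\|P_{A+[-K,K]}f\|_{L^p_x}+n^{-4}\|f\|_{L^p_x}.
\end{equation}
By \eqref{PA} and \eqref{transfer}, $\|P_Aq(t_0)\|^2\lesssim n^\alpha\log n$ for intervals $A$ of length $n^2$, and also for $A=\{|k|>\Lambda_n-K\}$. Fourier projections commute with the evolution in Lemma \ref{lin}. So \eqref{L4} gives
\[
\|q_B\|_4^4\lesssim n^{2\alpha}\log n,\qquad\|P_{>\Lambda_n-K}\,q_B\|_4\lesssim n^{-1/4}(n^\alpha\log n)^{1/2}.
\]
Together with \eqref{qqB} and \eqref{transfer}, these prove (c) and (d) when $n_0$ is large.
\end{proof}

\begin{remark}\label{equi}
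By (a), (b) and $|L_0v|\lesssim|v_x|^2+|\cE(v)|$, we have $\|u(t)-u(t')\|_{H^{-2}}\lesssim n^22^{-n}+n^2|t-t'|$ for all $n\geq n_0$. In view of \eqref{shell}, the solutions in Proposition \ref{apr} are equicontinuous in time with values in $H^s$, for every $s<1$. If their data are uniformly bounded, they form a relatively compact subset of $C([0,1],H^s)$. Splitting at frequency $2^n$ also gives $\|v-u\|_\infty\lesssim n^22^{-n/2}$.
\end{remark}

\section{Ill-posedness below the energy space}\label{IP}

\subsection{The target and the data}
Let $(z,w)$ be the coordinates of $\C^2$. Let $\chi$ be a smooth compactly supported real function equal to $1$ on the unit ball. For small $r>0$, the potential
\[
\mathsf K=|z|^2+|w|^2+\tfrac12\chi\big((z,w)/r\big)\operatorname{Re}(\bar z^2w^2)
\]
defines a K\"ahler metric, since the Hessian of the last term is $O(r^2)$. Fix such an $r$ and extend the perturbation periodically. This is our metric on $N$.

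In holomorphic coordinates, $\mathsf K_{a\bar e}(L_0v^a-\cE^a)=\mathsf K_{bc\bar e}v^b_xv^c_x$. So a smooth map $v=(z,w)$ with values in the ball $|v|<r$ satisfies
\begin{equation}\label{sys}
L_0z+\bar zwL_0w=\bar zw_x^2+O(|\cE|),\qquad L_0w+z\bar wL_0z=\bar wz_x^2+O(|\cE|).
\end{equation}
Eliminating $L_0z$ gives
\begin{equation}\label{weq}
L_0w=\bar wz_x^2+O\big(|w||w_x|^2+|w|^3|z_x|^2+|\cE|\big).
\end{equation}
The first equation in \eqref{sys} reads $L_0z+\frac12\bar zL_0(w^2)=O(|\cE|)$. Since $L_0\bar z=-\overline{L_0z}-2\bar z_{xx}$, the function $Z=z+\frac12\bar zw^2$ satisfies
\begin{equation}\label{Zeq}
L_0Z=-\partial_x(\bar z_xw^2)+O\big(|w|^2|v_x|^2+|\cE|\big).
\end{equation}

Choose $j_0$ with $\sum_{j\geq j_0}j^{\alpha/2}2^{-j}<r/8$, and define the free waves
\[
\zeta=-i\sum_{j\geq j_0}j^{\alpha/2}2^{-j}e^{i(2^jx+4^jt)},\qquad\psi_n=\Pi_n\zeta_x .
\]
For large $n$ put
\[
E_n=\|\psi_n(0)\|^2\sim n^{1+\alpha},\qquad e_n=e^{-i\pi/4}E_n^{-1/2}\psi_n(0),\qquad\beta_n=n^{10}2^{-n}.
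\]
By \eqref{sys}, $u_M=(\Pi_M\zeta,0)$ is a smooth solution. Let $\tilde u_M$ be the smooth solution with datum
\[
\tilde u_M(0)=\big(\Pi_M\zeta(0),\ \beta_Me_M\big).
\]
We have $\|\beta_Me_M\|_{H^1}\lesssim M^{-10}$. So both sequences of data tend to $(\zeta(0),0)$ in $H^s$ for all $s<1$, and Proposition \ref{apr} applies to $\tilde u_M$ for large $M$. By Remark \ref{equi} there is $T_0\in(0,1]$, independent of $M$, such that $|\tilde u_M|\leq r/2$ on $[0,T_0]\times\T$.

\subsection{The resonant interaction}

\begin{lemma}\label{res}
Let $\psi=\psi_n$ and $|I|=\tau\leq1$, and let $\varphi,\varphi'$ be free waves of unit $L^2_x$ norm. Then
\[
\int_I\int_{\T}\psi^2\bar\varphi\bar\varphi'=2\tau(\psi,\varphi)(\psi,\varphi')+O(\tau^{1/2}n^\alpha),\qquad\|\psi\varphi\|_2^2\lesssim\tau E_n+\tau^{1/2}n^\alpha .
\]
\end{lemma}

\begin{proof}
Expand in Fourier series. Let $\lambda,\mu$ be the frequencies of the two copies of $\psi$, and $k,k'$ those of the other two factors. The coefficients of $\psi$ are at most $n^{\alpha/2}$ in modulus, and
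\begin{equation}\label{lac}
\sup_{k\in\Z}\sum_{j:\,2^j\neq k}|k-2^j|^{-1/2}\lesssim1 .
\end{equation}
In the first integral $k'=\lambda+\mu-k$, and the time frequency is $-2(k-\lambda)(k-\mu)$. The terms with $k=\lambda$ or $k=\mu$ give the main term, up to an overlap of size $O(\tau n^\alpha)$. For the other terms the time integral is at most
\[
\tau^{1/2}|k-\lambda|^{-1/2}|k-\mu|^{-1/2}=\tau^{1/2}|k'-\mu|^{-1/2}|k'-\lambda|^{-1/2}.
\]
By \eqref{lac} and Schur's test in $(k,k')$, they contribute $O(\tau^{1/2}n^\alpha)$.

In $\int_I\int\psi\bar\psi\varphi\bar\varphi$ we have $k'=k+\lambda-\mu$, and the time frequency is $2(\lambda-\mu)(\mu-k)=2(\lambda-\mu)(\lambda-k')$. The terms where it vanishes contribute at most $2\tau E_n$. Schur's test bounds the others as before.
\end{proof}

Write $\tilde u_M=(z,w)$, and put $y(t)=U(-t)w(t)$ and $\Delta_n(t)=\|\Pi_n(z-\zeta)(t)\|$.

\begin{lemma}\label{step}
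Let $n$ be large, $\tau=n^{-3/2}$ and $I=[t_0,t_0+\tau]\subset[0,T_0]$. If $\|y(t_0)\|+\Delta_n(t_0)\leq10\beta_n$, then, uniformly in $M$,
\begin{align}
y(t_0+\tau)&=y(t_0)+2\tau E_n\,(e_n,y(t_0))\,e_n+O_{L^2_x}(n^{-1/2}\beta_n),\label{ystep}\\
\Delta_n(t_0+\tau)&\leq\Delta_n(t_0)+O(n^{-8}\beta_n).\label{Dstep}
\end{align}
\end{lemma}

\begin{proof}
Put $\beta=\beta_n$ and $\psi=\psi_n$, and let $v$ be given by Proposition \ref{apr}. By (a), replacing $\tilde u_M$ by $v$ changes $y$ and $\Delta_n$ by $O(n^{-8}\beta)$, and $\|\cE(v)\|_{4/3}\leq n^{-8}\beta$. So we now let $(z,w)$ denote $v$. By Remark \ref{equi}, $|v|<r$. Summing (c) and (d) over $O(n^{1/2})$ intervals gives, on $I$,
\begin{equation}\label{vI}
\|v_x\|_4\lesssim n^{1/8+\alpha},\qquad\|(1-\Pi_n)v_x\|_4\lesssim n^{-1/8+4\alpha}.
\end{equation}
In particular $\theta:=\tau^{1/4}\|v_x\|_4^2\lesssim n^{-1/8+2\alpha}$ is small. We use \eqref{inh} with $B=0$ throughout. Applied to \eqref{weq}, it gives $\|w\|_X\lesssim\beta+\theta\|w\|_X$. With (b), this yields
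\[
\|w\|_{L^\infty L^2}\lesssim\beta,\qquad\|w\|_4\lesssim n^{-3/16}\beta,\qquad\|w\|_\infty^2\lesssim n\beta .
\]

\emph{Step 1: the first component.} Since $\Lambda_n\beta=n^{-10}$, \eqref{Zeq} gives $\|L_0\Pi_nZ\|_{4/3}\lesssim n^{-8}\beta$. Also $\|Z-z\|_X\lesssim n^{-8}\beta$. So $\Pi_n(z-\zeta)$ differs by $O(n^{-8}\beta)$ in $X$ from the free wave with the same value at $t_0$. This proves \eqref{Dstep}, and also $\|\Pi_n(z-\zeta)\|_4\lesssim\beta$.

Let $\eta=v_x-(\psi,0)$. Bernstein's inequality gives $\|\Pi_n\eta\|_4\lesssim\Lambda_n\beta$. Hence \eqref{vI} implies
\[
\|\eta\|_4\lesssim n^{-1/8+4\alpha},\qquad\|\psi\|_4\lesssim n^{1/8+\alpha}.
\]
A free wave $\varphi$ of unit norm has $\|\varphi\|_4\lesssim n^{-3/16}$. By Lemma \ref{res} and H\"older's inequality,
\begin{equation}\label{bil}
\big\|(|\psi|+|\eta|)\varphi\big\|_2\lesssim n^{-1/4+\alpha/2}.
\end{equation}

\emph{Step 2: the second component.} Let $w_0=U(t-t_0)w(t_0)$. By \eqref{weq} and \eqref{bil},
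\begin{align*}
\|w-w_0\|_4&\lesssim\tau^{1/4}\|v_x\|_4\big\||v_x|w_0\big\|_2+\theta\|w-w_0\|_4+n^{-8}\beta\\
&\lesssim n^{-1/2+3\alpha/2}\beta+\theta\|w-w_0\|_4 ,
\end{align*}
and the last term can be absorbed. For a free wave $\varphi=U(t)\varphi_0$ of unit norm,
\[
\big(y(t_0+\tau)-y(t_0),\varphi_0\big)=-i\int_I\int_{\T}(L_0w)\bar\varphi .
\]
By \eqref{weq},
\[
|L_0w-\psi^2\bar w_0|\lesssim\big(|\psi||w-w_0|+|\eta||w|\big)\big(|\psi|+|\eta|\big)+|w|^3|v_x|^2+|\cE| .
\]
So, by \eqref{bil}, replacing $L_0w$ by $\psi^2\bar w_0$ costs at most a constant times
\[
\big(n^{-3/8+5\alpha/2}+n^{-5/16+4\alpha}\big)n^{-1/4+\alpha/2}\beta+n^{-8}\beta\lesssim n^{-1/2}\beta,
\]
because $9\alpha/2<1/16$. Lemma \ref{res} now gives
\[
y(t_0+\tau)-y(t_0)=-2i\tau\,(\psi(0),y(t_0))\,\psi(0)+O_{L^2_x}(n^{-1/2}\beta).
\]
Since $(e^{-i\pi/4})^2=-i$, this is \eqref{ystep}.
\end{proof}

\subsection{Proof of Theorem \ref{ill}}
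We claim that there is $n_1$, independent of $M$, such that for $n_1\leq n\leq M$ there is a time $t_n\in[0,\sum_{l>n}E_l^{-1}]$ with
\begin{equation}\label{ind}
\|y(t_n)-\beta_ne_n\|\leq\tfrac14\beta_n,\qquad\Delta_n(t_n)\leq\beta_n .
\end{equation}
Since $\sum_{l>n}E_l^{-1}\lesssim n^{-\alpha}$, all these times lie in $[0,T_0]$ if $n_1$ is large. For $n=M$ take $t_M=0$.

Assume \eqref{ind} for some $n>n_1$. Let $\tau=n^{-3/2}$ and $\gamma=2\tau E_n\sim n^{-1/2+\alpha}$. Write $y(t_n)=be_n+y^\perp$, where $b$ is real and $\operatorname{Re}(e_n,y^\perp)=0$. Then $|b-\beta_n|\leq\beta_n/4$ and $\|y^\perp\|\leq\beta_n/4$. The real linear map $y\mapsto y+\gamma(e_n,y)e_n$ multiplies $e_n$ by $1+\gamma$, multiplies $ie_n$ by $1-\gamma$, and fixes their orthogonal complement.

Let $\ell$ be the least integer with $(1+\gamma)^\ell b\geq2\beta_n$. Then $\ell\gamma\leq\log(8/3)+o(1)\leq1$ as $n\to\infty$. Apply Lemma \ref{step} $\ell$ times. The errors accumulate to $O(\ell n^{-1/2}\beta_n)=O(n^{-\alpha}\beta_n)$, so the hypothesis of the lemma holds at every step. At the time $t_{n-1}=t_n+\ell\tau\leq t_n+E_n^{-1}$ we obtain
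\[
\|y(t_{n-1})-2\beta_ne_n\|\leq\big(\tfrac14+o(1)\big)\beta_n,\qquad\Delta_{n-1}(t_{n-1})\leq\Delta_n(t_{n-1})\leq(1+o(1))\beta_n .
\]
Now $\beta_{n-1}=(2+o(1))\beta_n$ and $\|e_{n-1}-e_n\|=O(n^{-1/2})$. So \eqref{ind} holds for $n-1$, and the claim follows.

By Remark \ref{equi}, a subsequence of $\tilde u_M$ converges in $C([0,T_0],H^s)$, for every $s<1$, to a map $\tilde u=(\tilde z,\tilde w)$ with $\tilde u(0)=(\zeta(0),0)$. The solutions $u_M$ converge in the same spaces to $u=(\zeta,0)$. Letting $M\to\infty$ in \eqref{ind} gives
\[
\sup_{0\leq t\leq Cn^{-\alpha}}\|\tilde w(t)\|\geq\tfrac34\beta_n>0\qquad\text{for all large }n .
\]
Both maps take values in the ball of radius $r$, which embeds in $N$. Hence they differ on every interval $[0,T]$. \qed

\end{document}
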